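\documentclass[11pt]{amsart}
\usepackage{amsmath, amssymb, amsthm, mathtools, enumitem}
\usepackage[mathscr]{euscript}
\usepackage[hidelinks]{hyperref}
\usepackage[skip=4pt, indent=10pt]{parskip}

\newcommand\cB{\mathscr{B}}
\newcommand\cC{\mathscr{C}}
\newcommand\cD{\mathscr{D}}
\newcommand\cE{\mathscr{E}}
\newcommand\cH{\mathscr{H}}
\newcommand\cI{\mathscr{I}}
\newcommand\cL{\mathscr{L}}
\newcommand\cO{\mathscr{O}}
\newcommand\cT{\mathscr{T}}
\def\bC{\mathbf{C}}
\def\bQ{\mathbf{Q}}
\def\bR{\mathbf{R}}
\def\bV{\mathbf{V}}
\def\bZ{\mathbf{Z}}
\def\one{\mathbf{1}}
\def\sfB{\mathsf{B}}
\def\sfG{\mathsf{G}}
\def\sfH{\mathsf{H}}
\def\sfM{\mathsf{M}}
\def\sfP{\mathsf{P}}
\def\sfT{\mathsf{T}}
\def\sfU{\mathsf{U}}
\def\sfX{\mathsf{X}}
\def\sfY{\mathsf{Y}}
\def\sfZ{\mathsf{Z}}
\def\fg{\mathfrak{g}}
\def\fo{\mathfrak{o}}
\newcommand\tR{\widetilde{R}}
\newcommand\tS{\widetilde{S}}
\newcommand\tPi{\widetilde{\Pi}}
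\newcommand\bLambda{\overline{\Lambda}}
\newcommand\Wf{W^{\mathrm{fnt}}}
\newcommand\St{\mathsf{St}}
\newcommand\cpt{\mathrm{cpt}}
\DeclareMathOperator{\QCoh}{QCoh}
\DeclareMathOperator{\Coh}{Coh}
\DeclareMathOperator{\IndCoh}{IndCoh}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Shv}{Shv}
\DeclareMathOperator{\Nilp}{Nilp}
\DeclareMathOperator{\Loc}{Loc}
\DeclareMathOperator{\Bim}{Bim}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Fl}{Fl}
\DeclareMathOperator{\pt}{pt}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\PGL}{PGL}

\theoremstyle{plain}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\newtheorem{remark}[subsection]{Remark}

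\title{Tame local Betti Langlands for ramified groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
For every connected reductive group over $\bC((t))$, we identify the universal monodromic affine Hecke category, monoidally and with integer coefficients, with ind-coherent sheaves on the twisted Steinberg stack of the L-group. For split groups this is a theorem of Dhillon and Taylor. Our proof is independent of theirs, and it uses neither geometric Satake nor central sheaves.
\end{abstract}
\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
This paper proves the tame local Betti Langlands equivalence for all connected reductive groups over $F \coloneqq \bC((t))$. The split case is the main theorem of Dhillon and Taylor \cite{DT25b}. Like them we use integer coefficients. No prime is excluded, not even those that divide the degree of ramification.

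\subsection*{Background}
Bezrukavnikov \cite{Bez16} described the unipotent monodromic affine Hecke category by coherent sheaves on the Steinberg variety of the dual group. Bezrukavnikov and Riche \cite{BR24} did the same over fields whose characteristic is not too small. Ben-Zvi and Nadler \cite{BZN18} conjectured a version in which the monodromy varies over the whole dual torus, and this is proved over $\bZ$ in \cite{DT25a, DT25b}.

These results concern groups that are split over $F$. A general reductive group over $F$ is quasi-split but ramified. Examples are the unitary groups attached to $\bC((t^{1/2}))$ and the triality forms of $D_4$. The loop group is then twisted, and the monodromy of a Langlands parameter lies in a non-identity component of the L-group.

\subsection*{Notation}
Let $G$ be a connected reductive group over $F$. It is given by a pinned complex reductive group $G_0$ and a pinned automorphism $\sigma$ of finite order $d$:
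\[G(F) = \{\gamma \in G_0(\bC((u))) : \sigma(\gamma(e^{2\pi i/d}u)) = \gamma(u)\}, \qquad u^d = t.\]
Write $I$ for the prounipotent radical of an Iwahori subgroup, put $\Fl \coloneqq G(F)/I$, and set
\[\cH \coloneqq \Shv_{\Nilp}(I \backslash G(F)/I).\]
Its objects are complexes of sheaves of abelian groups on $\Fl$, in the analytic topology, that are locally constant along Iwahori orbits. As in \cite{DT25b}, there are no finiteness conditions.

Let $\sfG$ be the pinned group over $\bZ$ dual to $G_0$, with maximal torus $\sfT$ and negative Borel subgroup $\sfB$. The dual automorphism is again called $\sigma$. The coset $\sfG\sigma \subset \sfG \rtimes \langle \sigma \rangle$ acts on the flag variety. Define the twisted Grothendieck--Springer and Steinberg schemes
\[\widetilde{\sfG} \coloneqq \{(g, p) \in \sfG\sigma \times \sfG/\sfB : gp = p\}, \qquad \St \coloneqq \widetilde{\sfG} \times_{\sfG\sigma} \widetilde{\sfG}.\]
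By $\IndCoh_\sfG(\St)$ we mean the ind-completion of the category $\Coh_\sfG(\St)$ of bounded coherent complexes.

\subsection*{Statement of results}
Both categories are monoidal under convolution.

\begin{theorem}\label{Main}
For every connected reductive group $G$ over $\bC((t))$, there is a monoidal equivalence
\[\cH \simeq \IndCoh_\sfG(\St).\]
\end{theorem}

The equivalence matches left and right monodromy with the two maps from $\St$ to the coinvariant torus $\sfT_\sigma$. It sends the costandard sheaf of a dominant translation $\lambda$ to the line bundle $\cO(\lambda)$ on the diagonal. For $\sigma = 1$ the statement is Theorem 1.1 of \cite{DT25b}.

\subsection*{Recognition of the Hecke category}
We do not write down a functor from one side to the other. Instead we give five axioms that determine a monoidal category up to equivalence, and we check them on both sides. Four of them say that certain invertible objects behave like costandard sheaves. The fifth asks for a monoidal functor to graded bimodules.

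\begin{remark}
The grading is what lets us treat all isogeny types. It keeps track of the associativity constraint on the objects of length zero. On both sides it comes from a twisted Coxeter element $c\sigma$. On the constructible side, $c\sigma$ describes the torus that fixes an affine Whittaker character. On the coherent side, it indexes the Bruhat cell that contains the Steinberg section.
\end{remark}

\subsection*{The coherent side}
The geometric input is a calculation in relative rank one. Besides $\PGL_2$, this involves the nontrivial component of $\PGL_3 \rtimes \bZ/2$, where we compute with bilinear forms over $\bZ$. The braid relations and the vanishing of higher extensions are then deduced formally, using estimates on the weights of $2\check\rho$. In particular we need no vanishing theorems for Bott--Samelson varieties and no good filtrations.

\subsection*{Comparison to other work}
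Dhillon and Taylor start from Gaitsgory's central sheaves, prove an Arkhipov--Bezrukavnikov equivalence, and pass to endomorphisms of the Whittaker module. We use neither their equivalences nor central sheaves. We also do not prove that our equivalence agrees with theirs when $\sigma = 1$, nor that it is compatible with central sheaves.

Our strategy goes back to Soergel \cite{Soe90} and Bezrukavnikov--Yun \cite{BY13}, and we record generic decompositions of bimodules as Abe does \cite{Abe21}. Universal monodromic Soergel theory was developed by Taylor \cite{Tay25} and Eberhardt--Eteve \cite{EE24}, using the Whittaker functional of \cite{LNY24}. Our half-plane model in Section \ref{Constructible} is a variant of that functional.

The closest work on ramified groups is by Dhillon--Li--Yun--Zhu \cite{DLYZ25}. They describe Hecke categories of twisted loop groups by Soergel bimodules, at a fixed generalized monodromy and away from characteristic two. The idea of handling the components of the loop group with the stabilizer of an affine Whittaker character is theirs. They announce a spectral description with restricted variation for a sequel. We know of no earlier proof of a coherent realization for ramified groups.

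For split groups, restriction to a Kostant or Steinberg section was used to reach Soergel bimodules in \cite{Dod11, MR18, BR24}, and the affine braid group action was constructed in \cite{BR12}. Our proof of the braid relations is suggested by the exotic sheaves of \cite{Bez06}. The weight arguments are of the kind used in \cite{HL15}.

\subsection*{Related results}
Theorem \ref{Main} restricts to an equivalence between the objects supported over any closed subset of $\sfT_\sigma$. Taking the identity gives a unipotent monodromic equivalence for ramified groups.

The theorem also holds with coefficients in any field $k$. Indeed base change gives a fully faithful monoidal functor $\cH \otimes k \rightarrow \IndCoh_{\sfG_k}(\St_k)$. It is essentially surjective because the proof of Proposition \ref{Generation} works over $k$.

\section{Preliminaries}
In this section we fix the root combinatorics, define the graded ring that appears on both sides, and stratify the Steinberg stack.

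Categories are stable $\bZ$-linear $\infty$-categories unless they are called additive. Functors are derived, and $\Hom$ is the mapping complex. To `generate' means to generate as a thick subcategory. We write $A \equiv B$ modulo some objects if $A$ and $B$ become isomorphic in the Verdier quotient by those objects. The cone of an endomorphism $r$ of $A$ is $A/r$.

\subsection*{The Iwahori--Weyl group}
Roots and coroots are those of $\sfG$. Let $\Lambda$ be the character lattice of $\sfT$, which is the cocharacter lattice of the maximal torus $T_0 \subset G_0$. Put
\[V \coloneqq \Lambda \otimes \bQ, \qquad \Pi \coloneqq \Lambda^\sigma, \qquad \bLambda \coloneqq \Lambda/(1 - \sigma)\Lambda, \qquad R \coloneqq \bZ[\Pi].\]
The height $\hgt \lambda \coloneqq \langle \lambda, 2\check\rho \rangle$ is well defined on $\bLambda$.

Let $\Wf$ be the group of $\sigma$-fixed elements in the Weyl group of $\sfG$. Its simple reflections $s$ correspond to the $\sigma$-orbits $\fo$ of simple roots. There are two types.
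\begin{enumerate}
\item[-] In type I the roots in $\fo$ are orthogonal. Put $m_s \coloneqq 1$.
\item[-] In type II the orbit $\fo$ is a union of diagrams of type $A_2$. Put $m_s \coloneqq 2$.
\end{enumerate}
Let $a_s \in \Pi$ be the sum of the roots in $\fo$, and let $\check a_s$ be the sum of their coroots. Let $\alpha_s \in \bLambda$ be their common image, and put $\check\alpha_s \coloneqq m_s \check a_s$. For $\lambda \in \bLambda$, $\xi \in V^\sigma$ and $\alpha \in \fo$, we have
\begin{equation}\label{Reflection}
s\lambda = \lambda - \langle \lambda, \check\alpha_s \rangle \alpha_s, \qquad s\xi = \xi - \langle \xi, \check\alpha \rangle m_s a_s.
\end{equation}
The $\alpha_s$ are the simple roots of a reduced root system in $\bLambda$.

The Iwahori--Weyl group is $W \coloneqq \bLambda \rtimes \Wf$, see \cite{PR08}. Write $t_\lambda$ for translations and $\bar w \in \Wf$ for the linear part of $w$. The base alcove in $\bLambda \otimes \bR$ is the locus where all positive coroots of the reduced system take values in $(0,1)$. It defines the length function $\ell$ and the subgroup $\Omega$ of elements of length zero. We have $\Omega \simeq \Lambda/\Lambda'$, where $\Lambda'$ is generated by $(1 - \sigma)\Lambda$ and the roots.

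Each irreducible component contributes one more simple reflection $s_0 = t_\vartheta s_\vartheta$, where $\vartheta$ is its dominant short root. Write $\vartheta = x\alpha_r$ with $x \in \Wf$ and $r \in \Wf$ simple. For the simple reflections of $W$, define
\[\beta_s \coloneqq m_s a_s \quad (s \in \Wf), \qquad \beta_{s_0} \coloneqq x a_r, \qquad \delta_s \coloneqq e^{\beta_s} - 1 \in R.\]
Then $\beta_s$ is the coroot of the reductive quotient of the corresponding minimal parahoric subgroup of $G(F)$, see Section 2.1 of \cite{RLYG12}. Since $\beta_s$ pairs to $2$ with an integral functional, the torsion subgroup of $\Pi/\bZ\beta_s$ has order at most two.

\subsection*{The Coxeter lattice}
Choose one simple root $\alpha_1, \dots, \alpha_l$ from each orbit, and put $c \coloneqq s_{\alpha_1} \cdots s_{\alpha_l}$. For $E \subset \{1, \dots, l\}$, let $c_E$ be the corresponding subword. If $c_E\sigma$ fixes $v \in V$, then $\sigma v - v$ is a combination of the $\alpha_i$. These are independent in $\bLambda \otimes \bQ$, so $\sigma v = v$. It follows that
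\begin{equation}\label{Fixed}
V^{c_E\sigma} = \{v \in V^\sigma : \langle v, \check\alpha_i \rangle = 0 \text{ for } i \in E\}, \qquad \dim V^{c_E\sigma} = \dim V^\sigma - |E|.
\end{equation}
In particular $V^{c\sigma}$ is orthogonal to all coroots. Let $\lambda \mapsto \lambda_0$ be the $c\sigma$-invariant projection onto $V^{c\sigma}$. Its kernel is $\Lambda' \otimes \bQ$. Define $\eta: V \rightarrow V$ by
\[(1 - c\sigma)\eta\lambda = \lambda - \lambda_0, \qquad (\eta\lambda)_0 = 0,\]
and set
\[\tPi \coloneqq \{(\lambda, \xi) \in \Lambda' \times V^\sigma : \xi + \eta\lambda \in \Lambda\}.\]
We call $\lambda$ the degree of $(\lambda, \xi)$. The elements of degree zero form $\Pi$.

\begin{lemma}\label{Lattice}
There is an isomorphism
\[\Lambda \oplus \bZ^l \rightarrow \tPi, \qquad (\mu, k) \mapsto (\lambda, \mu - \eta\lambda), \quad \text{where } \lambda \coloneqq (1 - \sigma)\mu + \textstyle\sum k_i\alpha_i.\]
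For every $(\lambda, \xi) \in \tPi$, the vector $\xi$ pairs integrally with all coroots.
\end{lemma}
\begin{proof}
Let $P \subset V^\sigma$ consist of the vectors that pair integrally with all coroots. The coefficients of the $\alpha_i$ in $(1 - c)v$ are unitriangular in the numbers $\langle v, \check\alpha_i \rangle$. Hence $1 - c\sigma$ maps $P$ onto $\bigoplus \bZ\alpha_i$. Now
\[(1 - c\sigma)(\mu - \eta\lambda) = (1 - c)\sigma\mu - \textstyle\sum k_i\alpha_i \in \bigoplus \bZ\alpha_i,\]
and $V^{c\sigma} \subset P$. Therefore $\mu - \eta\lambda \in P$, so the map is well defined. It is a map of extensions of $\Lambda'$ by $\Pi$, hence an isomorphism.
\end{proof}

By Lemma \ref{Lattice} and \eqref{Reflection}, the group $\Wf$ acts on $\tPi$ by $x(\lambda, \xi) \coloneqq (\lambda, x\xi)$. Put $\tR \coloneqq \bZ[\tPi]$. This is a $\Lambda$-graded ring whose degree zero part is $R$. Let $\Bim$ be the derived category of graded $\tR$-bimodules.

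For $w = t_\lambda x \in W$, let $\tR_w \in \Bim$ be the free left module on a generator $m$ whose degree lifts $\lambda$, with right action $mr = x(r)m$. There are units of every degree in $\Lambda'$, so only the class of $\lambda$ in $\Omega$ matters. Hence $\tR_v \otimes_{\tR} \tR_w \simeq \tR_{vw}$.

\subsection*{The Steinberg stack}
Put $\sfX \coloneqq \widetilde{\sfG}/\sfG = \sfB\sigma/\sfB$, a smooth stack over $\bZ$. The function $e^\mu: \sigma t \mapsto \mu(t)$ on $\sfT\sigma$ has weight $(1 - \sigma)\mu$ for conjugation. Therefore we have a map $\sfX \rightarrow \Spec R$, and the line bundle $\cO(\lambda)$ on $\sfX$ depends only on $\lambda \in \bLambda$.

Two flags fixed by an element of $\sfG\sigma$ have relative position in $\Wf$. This stratifies $\St$, with
\[\St_x/\sfG = \sfB_x\sigma/\sfB_x, \qquad \sfB_x \coloneqq \sfB \cap x\sfB x^{-1}, \qquad x \in \Wf.\]
On $\St_x$ the two maps to $\Spec R$ differ by $x$. Each stratum is smooth of relative dimension $\dim \sfG$. Hence $\St$ is a local complete intersection, and it agrees with the derived fiber product.

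Convolution is $A * B \coloneqq p_{13*}(p_{12}^*A \otimes p_{23}^*B)$. It preserves $\Coh_\sfG(\St)$ because $\sfX$ is smooth and $p_{13}$ is proper. This category acts on $\Perf(\sfX)$. Write $J_\lambda$ for $\cO(\lambda)$ placed on the diagonal, so $J_0$ is the unit $\one$.

\begin{lemma}\label{Weights}
Let $N$ be a bounded below complex of $\sfB_x$-modules whose cohomology has only weights of nonnegative height. Then $\Gamma(\pt/\sfB_x, N) \simeq N^\sfT$. In particular $\Gamma(\sfX, \cO) \simeq R$, and $\Hom(\cO(\mu), \cO(\lambda)) \simeq 0$ when $\hgt \mu < \hgt \lambda$.
\end{lemma}
\begin{proof}
We may assume $N$ is a module. Let $\sfU_x$ be the unipotent radical of $\sfB_x$. The cohomology is computed by the $\sfT$-invariants in the Hochschild complex $N \otimes \cO(\sfU_x)^{\otimes \bullet}$. The roots of $\sfU_x$ are negative, so $\cO(\sfU_x)$ is the sum of $\bZ$ and of weight spaces of positive height. Hence the invariants form the constant cosimplicial group $N^\sfT$. For the last assertions, take $N = \cO(\sfB\sigma) \otimes (\lambda - \mu)$.
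\end{proof}

\section{Recognition of the Hecke category}
In this section we state the axioms and show that they determine the category. The proof identifies tilting objects with Soergel bimodules.

\subsection*{Hecke systems}
Let $\cC$ be a small idempotent complete monoidal category.

\begin{definition}
A Hecke system on $\cC$ consists of an isomorphism $\Hom(\one, \one) \simeq R$ and invertible objects $\nabla_w$ for $w \in W$, with $\nabla_1 = \one$. Writing $\Delta_w \coloneqq (\nabla_{w^{-1}})^{-1}$, we require the following.
\begin{enumerate}[label=(H\arabic*)]
\item\label{H1} If $\ell(vw) = \ell(v) + \ell(w)$, then $\nabla_v * \nabla_w \simeq \nabla_{vw}$.
\item\label{H2} For each simple reflection $s$, there is a triangle $\Delta_s \rightarrow \nabla_s \rightarrow \one/\delta_s$.
\item\label{H3} If $w \neq 1$, then $\Hom(\one, \nabla_w) \simeq 0$.
\item\label{H4} The $\nabla_w$ generate $\cC$.
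\item\label{H5} There is an exact monoidal functor $\bV: \cC \rightarrow \Bim$ that is the identity on $R$ and satisfies $\bV\nabla_w \simeq \tR_w$.
\end{enumerate}
\end{definition}

\begin{remark}\label{Length}
By \ref{H1} and \ref{H2} alone, any product of at most $k$ objects $\nabla_s^{\pm 1}$ lies in the subcategory generated by the $\nabla_w$ with $\ell(w) \leq k$.
\end{remark}

\begin{theorem}\label{Recognition}
Any two categories with Hecke systems are monoidally equivalent, by an equivalence that is the identity on $R$ and matches the objects $\nabla_w$.
\end{theorem}
\begin{proof}
\emph{Tilting objects.} Let $\Xi_s$ be the fiber product of $\nabla_s$ and $\one$ over $\one/\delta_s$. There are triangles
\begin{equation}\label{Tilting}
\one \rightarrow \Xi_s \rightarrow \nabla_s, \qquad \Delta_s \rightarrow \Xi_s \rightarrow \one.
\end{equation}
Hence $\Xi_s$ is dualizable, and its dual $\Xi_s^\vee$ fits into triangles of the same two shapes.

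Call an object `filtered' if it is an iterated extension of unshifted objects $\nabla_w$. Both $\Xi_s * \nabla_w$ and $\Xi_s^\vee * \nabla_w$ are extensions of $\nabla_w$ and $\nabla_{sw}$. To see this, use the first triangle if $sw > w$ and the second if $sw < w$.

Let $\cT \subset \cC$ be the full additive monoidal subcategory generated by the $\Xi_s$ and the $\nabla_\omega$ for $\omega \in \Omega$. If $A, B \in \cT$, then $A^\vee * B$ is filtered. By \ref{H3}, the complex
\[\Hom(A, B) \simeq \Hom(\one, A^\vee * B)\]
is concentrated in degree zero. Moreover $\cT$ generates $\cC$, by \ref{H4} and induction on length. Therefore the ind-completion of $\cC$ is the category of DG modules over $\cT$, with Day convolution. So it suffices to determine the ordinary monoidal category $\cT$.

\emph{Generic decompositions.} Let $Q$ be the fraction field of $R$. By \ref{H5}, conjugation by $\nabla_w$ acts on $R$ through $\bar w$. Hence the objects killed by a nonzero element of $R$ form a two-sided ideal. The quotient $\cC_Q$ by this ideal is monoidal, and its mapping complexes are $Q \otimes_R \Hom$.

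In $\cC_Q$ we have $\Delta_s \simeq \nabla_s$, so $\nabla_v * \nabla_w \simeq \nabla_{vw}$ for all $v, w$. By \ref{H3}, the $\nabla_w$ are pairwise orthogonal in $\cC_Q$, with endomorphisms $Q$. So every filtered object $A$ splits in $\cC_Q$ as $\bigoplus A^w$, where $A^w$ is a sum of copies of $\nabla_w$. This splitting is canonical, and it is compatible with morphisms and products.

Define an additive monoidal category $\cB$ as follows. An object is a graded bimodule $N$, free of finite rank on each side, with a decomposition
\[Q \otimes_R N = \textstyle\bigoplus_{w \in W} N^w\]
in which $N^w$ is a sum of copies of the bimodule $Q \otimes_R \tR_w$. Morphisms are graded bimodule maps that respect the decompositions. By the previous paragraph, $\bV$ lifts to a functor from filtered objects to $\cB$ that is compatible with products.

\emph{Fully faithfulness.} We claim that $\bV: \cT \rightarrow \cB$ is fully faithful. Monoidal functors preserve duals, so it suffices to show that $\Hom(\one, A) \simeq \Hom_\cB(\tR, \bV A)$ for filtered $A$. Consider the triangle
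\[A_1 \coloneqq \Hom(\one, A) \otimes_R \one \rightarrow A \rightarrow A'.\]
It is exact in $A$. So by \ref{H3}, the object $A_1$ is a sum of copies of $\one$, and $A'$ is an extension of objects $\nabla_w$ with $w \neq 1$. The bimodule $\bV A'$ embeds into $Q \otimes_R \bV A'$, which has no summand indexed by $1$. Hence $\Hom_\cB(\tR, \bV A') = 0$, and
\[\Hom_\cB(\tR, \bV A) = \Hom_\cB(\tR, \bV A_1) = \Hom(\one, A_1) = \Hom(\one, A).\]

\emph{The essential image.} It remains to see that the objects $\bV\nabla_\omega$ and $\bV\Xi_s$ of $\cB$ do not depend on $\cC$, up to isomorphism. For the former this is \ref{H5}.

The latter is the fiber product of $\tR_s$ and $\tR$ over $\tR/\delta_s$. The map $\tR_s \rightarrow \tR/\delta_s$ is surjective, because its fiber $\bV\Delta_s$ is concentrated in degree zero. So it sends a generator of degree zero to a unit of $R/\delta_s = \bZ[\Pi/\bZ\beta_s]$. The torsion of $\Pi/\bZ\beta_s$ has order at most two, so every such unit is $\pm e^\xi$ and lifts to a unit of $R$. After changing the generator, we may assume that it maps to $1$. This determines the bimodule $\bV\Xi_s$. Its decomposition is determined too, since $\bar s$ acts nontrivially on $R$.

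Thus $\cT$ is equivalent to a full monoidal subcategory of $\cB$ that does not depend on $\cC$. Finally, $\nabla_s$ is the cone of any generator of $\Hom(\one, \Xi_s) \simeq R$. So the resulting equivalence matches all $\nabla_w$.
\end{proof}

The next lemma will be used on both sides to verify \ref{H5}.

\begin{lemma}\label{Identify}
Let $s \in W$ be a simple reflection. Let $N$ be a graded bimodule that is free as a left module on a generator $m$ of degree zero, and write $mr = \phi(r)m$. Assume that
\begin{enumerate}[label=(\alph*)]
\item $N$ surjects onto the bimodule $\tR/\delta_s$,
\item $\phi$ agrees with $\bar s$ on $R$,
\item $\phi$ fixes $e^y$ for a set of $\Wf$-invariant elements $y \in \tPi$ whose degrees generate a subgroup of finite index in $\Lambda'$.
\end{enumerate}
Then $N \simeq \tR_s$.
\end{lemma}
\begin{proof}
By (a), $\phi$ is the identity modulo $\delta_s$, so it preserves the augmentation. All units of $\tR$ have the form $\pm e^y$. Hence $\phi$ comes from an endomorphism of the lattice $\tPi$. By (b) and (c), this agrees with $\bar s$ on a subgroup of finite index, and therefore everywhere.
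\end{proof}

\section{The constructible side}\label{Constructible}
In this section we equip the category $\cH^{\cpt}$ of compact objects with a Hecke system. Most of the work goes into an affine Whittaker module, which supplies \ref{H5}.

\subsection*{The principal realization}
Write the derived Lie algebra of $G_0$ as a sum $\bigoplus \fg_j$ of minimal $\sigma$-stable ideals. Let $h_j$ be the order of $c\sigma$ on the Cartan subalgebra of $\fg_j$. Let $\rho_j \in V^\sigma$ be half the sum of the positive roots of the dual factor. Normalize $\exp: V \otimes \bC \rightarrow T_0$ to have kernel $\Lambda$, and put
\[\theta \coloneqq \Ad(\exp \textstyle\sum \rho_j/h_j) \circ \sigma.\]
We use the following facts, see Theorem 7.6 of \cite{Spr74} and Sections 1 and 2 of \cite{RLYG12}.
\begin{enumerate}[label=(\roman*)]
\item\label{Kac1} The Kac coordinates of $\theta$ are all $1$. That is, the identity component $S$ of $G_0^\theta$ is the subtorus of $T_0$ with cocharacter lattice $\Pi$, and the $e^{2\pi i/h_j}$-eigenspace of $\theta$ on $\fg_j$ is the sum of one root line for each simple affine root of that factor.
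\item\label{Kac2} There is $g \in G_0$ such that $T' \coloneqq gT_0g^{-1}$ is $\theta$-stable, and conjugation by $g$ intertwines $c\sigma$ on $T_0$ with $\theta$ on $T'$. Moreover $e^{-2\pi i/h_j}$ is an eigenvalue of $c\sigma$ on the Cartan subalgebra of $\fg_j$.
\end{enumerate}
The references treat simple Lie algebras. The general case follows by passing to the power of $\theta$ that stabilizes a simple factor.

Let $z^N = t$, with $N$ sufficiently divisible. Conjugating by $t^{\sum \rho_j/h_j}$ identifies
\[G(F) \simeq \{\gamma \in G_0(\bC((z))) : \theta(\gamma(e^{2\pi i/N}z)) = \gamma(z)\}.\]
We take $I$ to consist of the loops that are regular at $z = 0$ with value $1$. The Iwahori subgroup is $SI$. Let $I^-$ consist of the loops that are polynomial in $z^{-1}$ with value $1$ at infinity. Birkhoff factorization shows that $I^- \times S \rightarrow \Fl$ is an open embedding.

The component of a loop in $\pi_0(G(F)) = \pi_1(G_0)_\sigma = \Omega$ is computed as follows. Put $t = e^{2\pi i\tau}$, lift $\gamma$ to a path $\tilde\gamma(\tau)$ in the universal cover of $G_0$, and take the class of $\theta(\tilde\gamma(\tau + 1))\tilde\gamma(\tau)^{-1}$.

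\subsection*{Standard sheaves}
The Iwahori orbit indexed by $w \in W$ is an $S$-torsor over an affine space of dimension $\ell(w)$. Let $\Delta_w$ be the extension by zero of its universal local system, placed in degree $-\ell(w) - \dim S$. These objects compactly generate $\cH$. Convolution is the $!$-convolution shifted by $\dim S$. Its unit is $\Delta_1$, whose endomorphisms are $R$.

\begin{proposition}\label{ConstructibleAxioms}
The $\Delta_w$ are invertible, and the objects $\nabla_w \coloneqq (\Delta_{w^{-1}})^{-1}$ of $\cH^{\cpt}$ satisfy \ref{H1}--\ref{H4}.
\end{proposition}
\begin{proof}
Multiplying orbits gives $\Delta_v * \Delta_w \simeq \Delta_{vw}$ when lengths add. In particular $\Delta_\omega$ is invertible for $\omega \in \Omega$.

Let $P_s$ be the minimal parahoric attached to a simple reflection $s$. Sheaves supported on $P_s$ form the finite Hecke category of its reductive quotient, a complex group with maximal torus $S$ and coroots $\pm\beta_s$. By the rank one calculation of \cite{Tay25, DT25a}, the inverse of $\Delta_s$ is the corresponding $*$-extension, and the cone of the natural map between them is $\one/\delta_s$.

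This gives invertibility, \ref{H1} and \ref{H2}. Then \ref{H4} follows from Remark \ref{Length}. For $w \neq 1$ we have $\Hom(\one, \nabla_w) \simeq \Hom(\Delta_{w^{-1}}, \one) \simeq 0$, which is \ref{H3}.
\end{proof}

\subsection*{The Whittaker character and its symmetries}
By \ref{Kac2}, we can choose a nonzero $\Psi_j \in \operatorname{Lie} T' \cap \fg_j$ on which $\theta$ acts by $e^{-2\pi i/h_j}$. Pairing $\Psi_j$ with the coefficient of $z^{-N/h_j}$ in the $j$th adjoint factor defines a homomorphism $\psi_j: I^- \rightarrow \bC$.

The vector $\Psi_j$ is semisimple, whereas a sum of root vectors for a proper subset of the simple affine roots is nilpotent. So by \ref{Kac1}, $\psi_j$ is nontrivial on the root subgroup $I^- \cap P_s$ for every $s$ in the $j$th factor. We parametrize this subgroup by $y_s: \bC \rightarrow I^-$ so that $\psi_j(y_s(\zeta)) = \zeta$.

For $\lambda \in \Lambda$, define the loop
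\[n_\lambda \coloneqq g\exp(-\eta\lambda)g^{-1} \cdot z^{N\lambda_0}.\]
The identity $-c\sigma\eta\lambda + \lambda_0 = -\eta\lambda + \lambda$ shows that $n_\lambda \in G(F)$, and that it lies in the component indexed by $\lambda$. The map $\lambda \mapsto n_\lambda$ is a homomorphism. Each $n_\lambda$ is the product of a constant in $T'$ and a central loop. Hence it normalizes $I$, $S$ and $I^-$, and it fixes every $\psi_j$.

Let $\tS$ be the group generated by $S$ and the $n_\lambda$. If $(\lambda, \xi) \in \tPi$, then $\exp \xi$ is central by Lemma \ref{Lattice}, so $n_\lambda = \exp \xi \in S$. Therefore $\pi_0(\tS) = \Omega$, the map $I^- \times \tS \rightarrow \Fl$ is an open embedding, and
\begin{equation}\label{Paths}
\tPi = \{(\lambda, \xi) \in \Lambda \times (V^\sigma \otimes \bC) : n_\lambda = \exp \xi\}.
\end{equation}

Given a local system $L$ on $\tS$, form $\bigoplus_{\mu \in \Lambda} L_{n_\mu}$. Let $(\lambda, \xi) \in \tPi$ act by parallel transport along the paths $n_\mu\exp(\tau\xi)$, for $0 \leq \tau \leq 1$. By \eqref{Paths}, these are all the homotopy classes of paths between the points $n_\mu$. Since $\tS$ is aspherical, we get an equivalence
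\begin{equation}\label{LocGraded}
\Loc(\tS) \simeq \{\text{complexes of $\Lambda$-graded $\tR$-modules}\}.
\end{equation}
It takes left translation by $n_\lambda$ to the shift of grading by $\lambda$.

\subsection*{The Whittaker module}
We need sheaves on $\Fl$ with unbounded support. Take the limit under $*$-restriction, over all closed finite unions $Y \subset \Fl$ of Iwahori orbits, of the categories of sheaves on $Y$ that are locally constant along right $S$-orbits. By base change, $\cH^{\cpt}$ acts on this limit by right convolution. The action commutes with left translation by the $n_\lambda$.

In place of the exponential sheaf we use the closed subset
\[M \coloneqq \{\gamma \in I^- : \re \psi_j(\gamma) \geq 0 \text{ for all } j\}.\]
For $L \in \Loc(\tS)$, let $L^M$ be the extension by zero to $\Fl$ of the pullback of $L$ to $M \times \tS$.

\begin{proposition}\label{Whittaker}
The functor $L \mapsto L^M$ is fully faithful, and its image is stable under $\cH^{\cpt}$. If $L$ is supported on $S$, then $L^M * \Delta_s \simeq (L')^M$, where $L'$ is supported on $S$ and has the same stalk as $L$, functorially in $L$.
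\end{proposition}
\begin{proof}
For $n \in \tS$, the set $\{\gamma \in M : \gamma n \in Y\}$ is stable under the rescalings $z \mapsto rz$ with $r > 0$. These contract it to $1$ if it is nonempty. This gives fully faithfulness.

Convolution with $\nabla_\omega$ is right translation by an element of $\tS$, so it preserves the image. Left translation by $n_\lambda$ preserves the image too, and it permutes the components of $\tS$ transitively. So by Proposition \ref{ConstructibleAxioms} it remains to prove the last assertion.

Let $s$ belong to the $j$th factor. Since $I^- = \ker \psi_j \cdot y_s(\bC)$, the preimage in $\Fl$ of the big cell of $G(F)/P_s$ is $\ker \psi_j \times P_s/I$. The sheaf $L^M$ is extended by zero from this open set. There it is the exterior product of $\bZ_{M \cap \ker \psi_j}$ and a sheaf $K$ on $P_s/I$. Namely $P_s/I$ is an $S$-torsor over $\mathbf{P}^1$ with the chart $y_s(\zeta)S$, and $K$ is the extension by zero of $L$ from $\{\re \zeta \geq 0\} \times S$. Convolution with $\Delta_s$ only affects the second factor.

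Consider the stalk of $K * \Delta_s$ at a point over $\zeta \in \mathbf{P}^1$. After integrating along $S$, it becomes
\[\Gamma_c(\{\zeta' \in \bC : \re \zeta' \geq 0, \ \zeta' \neq \zeta\}, L'')[1],\]
where $L''$ is a local system with the same stalk as $L$ that varies locally constantly with the point.
\begin{enumerate}
\item[-] If $\zeta = \infty$ or $\re \zeta < 0$, the domain is a closed half-plane. The stalk vanishes.
\item[-] If $\re \zeta \geq 0$, the half-open strip $0 \leq \re \zeta' < \re \zeta$ contributes nothing. So restriction to the punctured half-plane $\{\re \zeta' \geq \re \zeta, \ \zeta' \neq \zeta\} \simeq [0, \pi] \times \bR$ is an isomorphism. The result is the stalk of $L$.
\end{enumerate}
These punctured half-planes form a trivial family over $\{\re \zeta \geq 0\} \times S$. Hence $K * \Delta_s$ is locally constant on this set and vanishes elsewhere, as required.
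\end{proof}

\begin{theorem}\label{ConstructibleSystem}
The objects $\nabla_w$ form a Hecke system on $\cH^{\cpt}$.
\end{theorem}
\begin{proof}
Only \ref{H5} is left. By \eqref{LocGraded} and Proposition \ref{Whittaker}, $\cH^{\cpt}$ acts on graded $\tR$-modules by continuous functors that commute with shifts of the grading. Such an action is a monoidal functor $\bV: \cH^{\cpt} \rightarrow \Bim$. It is the identity on $R$, which acts by right monodromy.

Let $\omega \in \Omega$ be the class of $\lambda$. Then $\nabla_\omega$ acts as right translation by $n_\lambda$. Since $\exp(\tau\xi)n_\lambda = n_\lambda\exp(\tau\bar\omega^{-1}\xi)$, we get $\bV\nabla_\omega \simeq \tR_\omega$.

Let $s$ be a simple reflection. By Proposition \ref{Whittaker}, $\bV\Delta_s$ is free as a left module on one generator of degree zero. So the same holds for its inverse $\bV\nabla_s$. We check the hypotheses of Lemma \ref{Identify}.
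\begin{enumerate}[label=(\alph*)]
\item This follows from \ref{H2}.
\item The left and right monodromy of $\nabla_s$ differ by $\bar s$.
\item The $\lambda$ with $n_\lambda = 1$ form a subgroup of finite index in $\Lambda'$. For these, $e^{(\lambda, 0)}$ is the tautological trivialization of left translation by $n_\lambda$, which commutes with right convolution.
\end{enumerate}
Therefore $\bV\nabla_s \simeq \tR_s$. Now \ref{H1} gives $\bV\nabla_w \simeq \tR_w$ for all $w$.
\end{proof}

\section{The rank one calculation}
From now on we work in $\Coh_\sfG(\St)$. In this section we define $\nabla_s$ for a simple reflection $s \in \Wf$, and we compute how it commutes with the $J_\lambda$.

\subsection*{Two models}
Let $\sfP \supset \sfB$ be the parabolic attached to the orbit $\fo$ of $s$. Consider
\[\pi: \sfX \rightarrow \sfP\sigma/\sfP, \qquad \sfY = \sfY_s \coloneqq \sfX \times_{\sfP\sigma/\sfP} \sfX \subset \St/\sfG.\]
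The adjoint Levi factor of $\sfP$ is a product $\sfH^k$ whose factors are permuted cyclically by $\sigma$, and $\sfH^k\sigma/\sfH^k \simeq \sfH\sigma^k/\sfH$. Hence $\pi$ is a flat base change of one of two families.
\begin{enumerate}
\item[-] In type I, it is the family of lines fixed by an element of $\PGL_2$.
\item[-] In type II, it is the family of flags $\ell \subset H$ in a module of rank three that satisfy $b(\ell, H) = b(H, \ell) = 0$. Here $b$ is a nondegenerate bilinear form, taken up to scaling.
\end{enumerate}
In type II, choose a basis adapted to the flag. Then $b_{11} = b_{12} = b_{21} = 0$, the entries $b_{13}, b_{22}, b_{31}$ are units, and $b_{13}/b_{31} = e^{\pm a_s}$.

The tangent complex of $\pi$ at $g \in \sfB\sigma$ is $1 - g: \mathfrak{p}/\mathfrak{b} \rightarrow \mathfrak{p}/\mathfrak{b}$. So the dualizing sheaf $\omega_\pi$ is trivial. The simple root spaces contribute $1 - e^{a_s}$ to the determinant of $1 - g$. In type II the remaining root spaces contribute $1 + e^{a_s}$. In both cases
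\begin{equation}\label{Determinant}
\det(1 - g) = -\delta_s.
\end{equation}

Like $\St$, the stack $\sfY$ is a local complete intersection and agrees with the derived fiber product. It is the union of the diagonal and the closure $\sfZ$ of $\St_s/\sfG$. It is generically reduced by \eqref{Determinant}, hence reduced.

\subsection*{Reflection kernels}
Define $\Delta_s \subset \cO_\sfY$ to be the ideal of the diagonal, and put $\nabla_s \coloneqq \cO_\sfZ$. Exchanging the two factors of $\St$ reverses convolution and fixes $\Delta_s$, $\nabla_s$ and $J_\lambda$. We call this operation transposition.

\begin{proposition}\label{RankOne}
Write $\alpha \coloneqq \alpha_s$.
\begin{enumerate}[label=(\alph*)]
\item\label{R1} There is a triangle $\Delta_s \rightarrow \nabla_s \rightarrow \one/\delta_s$.
\item\label{R2} The objects $\Delta_s$ and $\nabla_s$ are inverse to each other, and both fix $\cO \in \Perf(\sfX)$.
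\item\label{R3} If $\langle \lambda, \check\alpha \rangle = 0$, then $J_\lambda * \nabla_s \simeq \nabla_s * J_\lambda$. If $\langle \lambda, \check\alpha \rangle = 1$, then $J_\lambda * \Delta_s \simeq \nabla_s * J_{s\lambda}$.
\item\label{R4} There is a triangle $\nabla_s * J_{-\alpha} \rightarrow J_\alpha * \Delta_s \rightarrow \one/(e^{a_s} - 1)$.
\end{enumerate}
\end{proposition}
\begin{proof}
First we prove \ref{R1}. The first projection $p: \sfY \rightarrow \sfX$ satisfies $p^!\cO \simeq \cO_\sfY$, and the diagonal is a section of it. So $\underline{\Hom}_\sfY(\one, \cO_\sfY) \simeq \one$. This sheaf is the annihilator of $\Delta_s$, which is the ideal of $\sfZ$. Thus there is a triangle $\one \rightarrow \cO_\sfY \rightarrow \nabla_s$, and
\begin{equation}\label{Dual}
\underline{\Hom}_\sfY(\Delta_s, \cO_\sfY) \simeq \nabla_s.
\end{equation}
Locally on $\sfB\sigma \times \sfP/\sfB$, the diagonal is cut out by a regular sequence $y$. The stack $\sfY$ is cut out by a regular sequence $Cy$, for a square matrix $C$. The annihilator of $(y)$ modulo $(Cy)$ is generated by $\det C$. On the diagonal this is a unit times $\delta_s$, by \eqref{Determinant}. So the injection $\Delta_s \rightarrow \cO_\sfZ$ has cokernel $\one/\delta_s$.

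Next we prove \ref{R2}. By Lemma \ref{DirectImage} below, $\cE \coloneqq \pi_*\cO$ is an extension of a line bundle $\cL$ by $\cO$, and $\pi^*\cL$ is trivial. Hence
\[\Delta_s * \cO \simeq \ker(\pi^*\cE \rightarrow \cO) \simeq \pi^*\cL \simeq \cO.\]
By \eqref{Dual} and Grothendieck duality, $\nabla_s * \cO$ is the dual of this line bundle. In particular $\Gamma(\sfZ, \cO) = R$.

Similarly $\cO_\sfY * \cO_\sfY \simeq \cO_\sfY \otimes \cE$, and its map to $\one * \cO_\sfY$ is split by the unit of $\cE$. Therefore $\Delta_s * \cO_\sfY \simeq \cO_\sfY \otimes \cL \simeq \cO_\sfY$. It follows that $\Delta_s * \nabla_s$ is the cone of a map $\Delta_s \rightarrow \cO_\sfY$. By \eqref{Dual}, this map is the inclusion multiplied by some $f \in R$.

Now let this cone act on $\cO$. We get the cone of $f$ times the inclusion of a line subbundle into $\pi^*\cE$. But we also get $\Delta_s * \nabla_s * \cO \simeq \cO$. So $f$ is a unit, and $\Delta_s * \nabla_s \simeq \one$. Transposition gives $\nabla_s * \Delta_s \simeq \one$.

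For the remaining parts, let $D_\gamma \subset \sfP/\sfB \times \sfP/\sfB$ be the Schubert divisor indexed by $\gamma \in \fo$. For $\lambda \in \Lambda$, Chevalley's formula gives an equivariant isomorphism
\[\cO(\lambda) \boxtimes \cO(-s\lambda) \simeq \cO(\textstyle\sum_{\gamma \in \fo} \langle \lambda, \check\gamma \rangle D_\gamma).\]
An element of $\sfP\sigma$ carries $D_\gamma$ to $D_{\sigma\gamma}$, and on $\sfY$ it fixes both flags. Hence all the $D_\gamma$ cut out the same closed substack of $\sfY$. This substack contains the diagonal and misses $\St_s$. So it meets $\sfZ$ in an effective Cartier divisor $D$, and its ideal $\cI \subset \Delta_s$ is isomorphic to $\cO_\sfZ(-D)$. We obtain
\begin{equation}\label{Chevalley}
J_\lambda * \nabla_s * J_{-s\lambda} \simeq \cO_\sfZ(\langle \lambda, \check a_s \rangle D).
\end{equation}
This proves the first half of \ref{R3}.

Suppose that $s$ has type I. The intersection of the $D_\gamma$ is the diagonal, so $\Delta_s = \cI \simeq \cO_\sfZ(-D)$. Now \eqref{Chevalley} gives the second half of \ref{R3}. It also gives $J_\alpha * \Delta_s * J_\alpha \simeq \cO_\sfZ(D)$. The diagonal of $\mathbf{P}^1$ has normal bundle $\cO(\alpha)$, so there is a triangle $\cO_\sfZ \rightarrow \cO_\sfZ(D) \rightarrow J_\alpha/\delta_s$. Convolving on the right with $J_{-\alpha}$ gives \ref{R4}.

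Suppose that $s$ has type II. The second half of \ref{R3} is vacuous. Since $\langle \alpha, \check a_s \rangle = 1$, formula \eqref{Chevalley} gives $\cI \simeq J_{-\alpha} * \nabla_s * J_{-\alpha}$. So \ref{R4} amounts to
\begin{equation}\label{Thickening}
\Delta_s/\cI \simeq J_{-\alpha}/(e^{a_s} - 1).
\end{equation}
This sheaf is supported on the diagonal, so we may compute near it. Take the Schubert divisor $\ell' \subset H$, and write the second flag as
\[\ell' = \langle e_1 + xe_2 \rangle, \qquad H' = \langle e_1 + xe_2, \ e_2 + ye_3 \rangle.\]
The equations $b(\ell', H') = b(H', \ell') = 0$ become
\[b_{22}x^2 = 0, \qquad b_{22}x + (b_{13} + b_{23}x)y = 0, \qquad b_{22}x + (b_{31} + b_{32}x)y = 0.\]
The first two say that $x^2 = 0$ and $y = -b_{22}x/b_{13}$. The third then says that $(b_{13} - b_{31})x = 0$. So $\Delta_s/\cI$ is generated by $x$, whose annihilator on the diagonal is $(e^{a_s} - 1)$. Invariantly, $x$ is the section $\ell' \rightarrow H/\ell$ of a line bundle that restricts to $\cO(\alpha)$ on the diagonal. This proves \eqref{Thickening}.
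\end{proof}

The proof relied on the following calculation.

\begin{lemma}\label{DirectImage}
The cone of $\cO \rightarrow \pi_*\cO$ is a line bundle $\cL$, and $\pi^*\cL$ is trivial.
\end{lemma}
\begin{proof}
In both models, $\sfX$ is the zero locus of a regular section of a vector bundle on the flag bundle of $\sfH$. Consider its Koszul complex along the fibers. In type I the terms are $\cO$ and $\cO(-2)$.

In type II the dual of the vector bundle is $\ell \otimes H + H \otimes \ell$. This is filtered by line bundles of weights $-2\varpi_1, -\varpi_2, -\varpi_2$. So the two middle Koszul terms are filtered by line bundles of weights
\[-2\varpi_1, \qquad -\varpi_2, \qquad -2\varpi_1 - \varpi_2, \qquad -2\varpi_2.\]
All of these are acyclic over $\bZ$. Two are $\cO(-2)$ pulled back from a projective plane, and the other two have degree $-1$ along a $\mathbf{P}^1$-fibration.

In both types the last Koszul term is the relative canonical bundle, twisted by a line bundle $\cL$ from the base. So the cone is $\cL$. The adjunction formula gives $\pi^*\cL \simeq \omega_\pi^{-1}$, which is trivial.
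\end{proof}

\subsection*{Bernstein relations}
We will mostly use Proposition \ref{RankOne} in the following form.

\begin{lemma}\label{Bernstein}
Let $\lambda \in \bLambda$, and put $n \coloneqq \langle \lambda, \check\alpha_s \rangle$.
\begin{enumerate}[label=(\alph*)]
\item\label{B1} If $n > 0$, then modulo the $J_{\lambda - k\alpha_s}$ with $0 < k < n$ we have
\[J_\lambda * \Delta_s \equiv \nabla_s * J_{s\lambda} \quad \text{ and } \quad \Delta_s * J_\lambda \equiv J_{s\lambda} * \nabla_s.\]
\item\label{B2} For any $n$, the four objects $J_\lambda * \nabla_s^{\pm 1}$ and $\nabla_s^{\pm 1} * J_{s\lambda}$ are congruent modulo the $J_\mu$ with $\mu$ in the $\alpha_s$-string from $\lambda$ to $s\lambda$, endpoints included.
\end{enumerate}
\end{lemma}
\begin{proof}
Write $\alpha \coloneqq \alpha_s$. For $n = 1, 2$, the first congruence in \ref{B1} follows from parts \ref{R3} and \ref{R4} of Proposition \ref{RankOne}. For $n \geq 3$, put $\mu \coloneqq \lambda - \alpha$. Then
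\[J_\mu * J_\alpha * \Delta_s \equiv J_\mu * \nabla_s * J_{-\alpha} \equiv J_\mu * \Delta_s * J_{-\alpha} \equiv \nabla_s * J_{s\mu - \alpha}.\]
The first step holds modulo $J_{\lambda - \alpha}$, and the second modulo $J_{\lambda - 2\alpha}$. The third holds by induction, modulo the $J_{\lambda - k\alpha}$ with $2 < k < n$. Transposition gives the second congruence. Part \ref{B2} follows from \ref{B1}, applied to $\lambda$ or $s\lambda$, and from parts \ref{R1} and \ref{R3} of Proposition \ref{RankOne}.
\end{proof}

\section{Braid relations}
In this section we define $\nabla_w$ for all $w \in W$, and we verify \ref{H1} and \ref{H2}. The finite braid relations are detected by the action on $\Perf(\sfX)$. The affine ones then follow formally.

\subsection*{Finite braid relations}
The idea is to characterize the image of an ample line bundle by orthogonality.

\begin{proposition}\label{FiniteBraid}
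For a reduced word $x = s_1 \cdots s_k$ in $\Wf$, the isomorphism class of $\nabla_x \coloneqq \nabla_{s_1} * \cdots * \nabla_{s_k}$ depends only on $x$.
\end{proposition}
\begin{proof}
It is equivalent to prove this for $A \coloneqq \Delta_{s_1} * \cdots * \Delta_{s_k}$. Fix a strictly dominant $\lambda$. Let $\cD \subset \Perf(\sfX)$ be generated by the $\cO(\mu)$ such that $\hgt(y\mu) < \hgt \lambda$ for all $y \in \Wf$.

This set of $\mu$ is convex and $\Wf$-stable. So $\cD$ is stable under all $\nabla_s^{\pm 1}$, by Lemma \ref{Bernstein}\ref{B2} and Proposition \ref{RankOne}\ref{R2}. Hence so is its right orthogonal $\cD^\perp$. Lemma \ref{Weights} gives $\cO(\lambda) \in \cD^\perp$, and therefore $A * \cO(\lambda) \in \cD^\perp$.

The set of $\mu$ also contains the interior of every string joining two points $\nu$ and $s\nu$ of $\Wf\lambda$. Since the word is reduced, $\langle s_{i+1} \cdots s_k\lambda, \check\alpha_{s_i} \rangle > 0$ for each $i$. So Lemma \ref{Bernstein}\ref{B1} gives
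\[A * \cO(\lambda) \equiv \cO(x\lambda) \quad \text{ modulo } \cD.\]
The functor $\cD^\perp \rightarrow \Perf(\sfX)/\cD$ is fully faithful. Therefore $A * \cO(\lambda)$ does not depend on the word.

Let $A'$ come from another reduced word. Then $A^{-1} * A'$ fixes $\cO(\lambda)$ for all strictly dominant $\lambda$. It also commutes with $R$, because conjugation by $\Delta_s$ acts on $R$ through $s$. Lemma \ref{Graph} gives $A \simeq A'$.
\end{proof}

The last step used the following criterion.

\begin{lemma}\label{Graph}
Let $B \in \Coh_\sfG(\St)$. Assume that the two actions of $R$ on $B$ agree, and that $B * \cO(\lambda) \simeq \cO(\lambda)$ for all strictly dominant $\lambda$. Then $B \simeq \one$.
\end{lemma}
\begin{proof}
Fix a strictly dominant $\lambda \in \Lambda$. Then $p_2^*\cO(\lambda)$ is relatively ample for $p_1: \St \rightarrow \widetilde{\sfG}$, and $p_{1*}(B \otimes p_2^*\cO(n\lambda))$ is a line bundle for all $n > 0$. By Serre vanishing, $B$ is a sheaf, flat over $\widetilde{\sfG}$, with Hilbert polynomial $1$. So it is a line bundle on a section of $p_1$.

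The two maps to $\Spec R$ agree on this section, whereas on $\St_x$ they differ by $x$. So the generic point of the section lies on the diagonal, and the section is the diagonal. Finally $B * \cO(\lambda) \simeq \cO(\lambda)$ shows that the line bundle is trivial.
\end{proof}

\subsection*{Affine braid relations}
The next proposition is a form of the Bernstein presentation of the affine braid group. We include a proof, because $\bLambda$ is arbitrary and may have torsion.

\begin{proposition}\label{AffineBraid}
The objects $\nabla_x$ extend to a family of invertible objects $\nabla_w$, for $w \in W$, that satisfies \ref{H1}, \ref{H2} and the following properties.
\begin{enumerate}[label=(\alph*)]
\item\label{A1} If $\mu$ is dominant, then $\nabla_{t_\mu} \simeq J_\mu$.
\item\label{A2} Every $w$ can be written as $yt_\mu x^{-1}$, with $x, y \in \Wf$ and $\mu$ dominant, in such a way that $\nabla_w \simeq \nabla_y * J_\mu * \nabla_x^{-1}$.
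\end{enumerate}
\end{proposition}
\begin{proof}
We calculate in the group of isomorphism classes of invertible objects. For $w \in W$ and $x \in \Wf$, write $wx = yt_\mu$ and put
\[\kappa(w, x) \coloneqq \nabla_y J_\mu \nabla_x^{-1}.\]
By construction
\begin{equation}\label{Cocycle}
\kappa(vw, x) = \kappa(v, \bar wx)\kappa(w, x).
\end{equation}

Let $r \in \Wf$ be a simple reflection with root $\alpha$, and suppose that $x\alpha > 0$. Then
\[\kappa(w, xr) = \nabla_{yr}J_{r\mu}\Delta_r\nabla_x^{-1}.\]
By Proposition \ref{RankOne}\ref{R3}, this equals $\kappa(w, x)$ in two cases. The first is that $y\alpha > 0$ and $\langle \mu, \check\alpha \rangle = 0$. The second is that $y\alpha < 0$ and $\langle \mu, \check\alpha \rangle = -1$.

Let $\mathbf{a}$ be the base alcove. The element $w$ carries the strip $0 < x\check\alpha < 1$ to the strip $0 < y\check\alpha - \langle \mu, \check\alpha \rangle < 1$. The two cases are exactly those in which the second strip contains $\mathbf{a}$. Thus $\kappa(w, x) = \kappa(w, xr)$ unless some wall parallel to $x\check\alpha = 0$ separates $\mathbf{a}$ from $w^{-1}\mathbf{a}$.

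For $\omega \in \Omega$, it follows that $\nabla_\omega \coloneqq \kappa(\omega, x)$ is independent of $x$. For a simple reflection $s \in W$, let $f_s$ be an affine function that vanishes on its wall and is positive on $\mathbf{a}$. Let $C$ be the dominant chamber. Then $\kappa(s, x)$ depends only on the sign of the linear part of $f_s$ on $xC$. Define $\nabla_s$ to be the value for the positive sign. For $s \in \Wf$ this agrees with the earlier definition.

Given $w$, choose $p \in \mathbf{a}$ close to the origin, and choose $x$ so that $p - w^{-1}p$ lies in the closure of $xC$. Let $w = w_1 \cdots w_k$ be any length additive factorization into simple reflections and elements of $\Omega$. If $w_i = s$ is a reflection, then $f_s \circ w_{i+1} \cdots w_k$ is positive at $p$ and negative at $w^{-1}p$. So its linear part is positive on $xC$. Now \eqref{Cocycle} gives
\[\nabla_{w_1} \cdots \nabla_{w_k} = \kappa(w, x).\]
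The right side does not depend on the factorization. We call it $\nabla_w$, and \ref{H1} follows.

If $wx = yt_\mu$, then $x^{-1}(p - w^{-1}p) = \mu + x^{-1}p - y^{-1}p$ is dominant. Since $p$ is small, $\mu$ is dominant, which proves \ref{A2}. For a dominant translation we may take $x = 1$, which proves \ref{A1}.

For $s \in \Wf$, axiom \ref{H2} is Proposition \ref{RankOne}\ref{R1}. For $s_0 = t_\vartheta s_\vartheta$ with $\vartheta = x\alpha_r$, we have $s_0xr = xt_{\alpha_r}$ and
\[\nabla_{s_0} = \kappa(s_0, xr) = \nabla_x(J_{\alpha_r}\Delta_r)\nabla_x^{-1}.\]
Conjugating the triangle of Proposition \ref{RankOne}\ref{R4} by $\nabla_x$ gives a triangle $\Delta_{s_0} \rightarrow \nabla_{s_0} \rightarrow \one/(e^{xa_r} - 1)$, as required.
\end{proof}

\section{Orthogonality and generation}
In this section we verify \ref{H3} and \ref{H4}. Both come from the action of the cocharacter $2\check\rho$, which is fixed by $\sigma$. Write $h(A) \coloneqq \Hom(\one, A)$. Note that $h$ is unchanged when $A$ is conjugated by an invertible object.

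\subsection*{Orthogonality}
We begin with a bound on weights, which is sharp for the unit and crude in general.

\begin{lemma}\label{Crude}
Let $\lambda \in \bLambda$.
\begin{enumerate}[label=(\alph*)]
\item\label{C1} We have $h(\one) \simeq R$. If $\hgt \lambda \geq 0$ and $\lambda \neq 0$, then $h(J_\lambda) \simeq 0$.
\item\label{C2} For fixed $A \in \Coh_\sfG(\St)$, we have $h(A * J_\lambda) \simeq 0$ when $\hgt \lambda$ is large enough.
\end{enumerate}
\end{lemma}
\begin{proof}
Write $\St/\sfG = \{(g, p) \in \sfB\sigma \times \sfG/\sfB : gp = p\}/\sfB$. The diagonal is $\sfB\sigma \times \{1\}$. Let $N$ be the $!$-restriction of $A$ to it, a bounded below complex of $\sfB$-modules. Then $h(A * J_\lambda) = \Gamma(\pt/\sfB, N \otimes \lambda)$. We estimate the heights of the weights of $N$.

Let $y_i$ be root coordinates on the big cell $\sfU^+ \subset \sfG/\sfB$. They have negative height. Work on the affine open set where both $p$ and $gp$ lie in the big cell. It contains the diagonal and is stable under $2\check\rho$. The diagonal is cut out by the regular sequence $y_i$. The Steinberg stack is cut out by the regular sequence $y_i(gp) - y_i(p)$, whose members are also homogeneous of negative height.

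Tate's resolution \cite{Tat57} is a free resolution of the structure sheaf of the diagonal over that of the Steinberg stack. It is the tensor product of the Koszul complex on the $y_i$ with a divided power algebra. All of its exterior and divided power generators have negative height.

If $A = \one$, then $N$ is therefore computed by a complex with weights of nonnegative height, whose height zero part is $\cO(\sfT\sigma)$ in degree zero. For $\hgt \lambda \geq 0$, Lemma \ref{Weights} gives $h(J_\lambda) = (\cO(\sfT\sigma) \otimes \lambda)^\sfT$. This proves \ref{C1}.

For general $A$, the Koszul cohomology of $A$ is finitely generated over $\cO(\sfB\sigma)$. So its heights are bounded below. Dualizing the divided power algebra only raises heights, so the heights in the cohomology of $N$ are bounded below as well. Lemma \ref{Weights} gives \ref{C2}.
\end{proof}

The Bernstein relations turn the crude bound into a sharp one.

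\begin{proposition}\label{Orthogonality}
Axiom \ref{H3} holds.
\end{proposition}
\begin{proof}
We first prove the following statement, by induction on the length $k$ of $u \in \Wf$.
\begin{enumerate}
\item[($\star$)] If $\hgt \lambda \geq 0$ and $(u, \lambda) \neq (1, 0)$, then $h(\nabla_u * J_\lambda) \simeq 0$.
\end{enumerate}
The case $k = 0$ is Lemma \ref{Crude}\ref{C1}. For $k > 0$, choose a reduced word $u = s_1 \cdots s_k$ and a strictly dominant $\nu$. Put
\[\nu_i \coloneqq s_i \cdots s_1\nu, \qquad A_i \coloneqq \nabla_{s_1} * \cdots * \nabla_{s_i} * J_{\nu_i} * \nabla_{s_{i+1}} * \cdots * \nabla_{s_k}.\]
We have $\langle \nu_{i-1}, \check\alpha_{s_i} \rangle > 0$. By Lemma \ref{Bernstein}\ref{B1} and Proposition \ref{RankOne}\ref{R1}, $A_{i-1} \equiv A_i$ modulo the objects
\begin{equation}\label{Error}
\nabla_{s_1} * \cdots * \nabla_{s_{i-1}} * J_\mu * \nabla_{s_{i+1}} * \cdots * \nabla_{s_k},
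\end{equation}
where $\mu \neq \nu_i$ lies in the string from $\nu_{i-1}$ to $\nu_i$.

Move $J_\mu$ to the right using Lemma \ref{Bernstein}\ref{B2}. By Remark \ref{Length}, the object \eqref{Error} lies in the subcategory generated by objects $\nabla_v * J_{\mu'}$ with $v \in \Wf$ and $\ell(v) < k$. Here $\mu'$ is in the convex hull of the points $y\mu$, where $y$ runs over subwords of $s_k \cdots s_{i+1}$.

For such $y$, the element $ys_i \cdots s_1$ is at most $u^{-1}$ in the Bruhat order, and $ys_{i-1} \cdots s_1$ is strictly smaller than $u^{-1}$. Therefore $\hgt(y\nu_i) \geq \hgt \nu_k$ and $\hgt(y\nu_{i-1}) > \hgt \nu_k$. Since $\mu \neq \nu_i$, we conclude that $\hgt \mu' > \hgt \nu_k$.

By induction, the functor $h(- * J_{\lambda - \nu_k})$ thus kills all the objects \eqref{Error}. Hence
\[h(\nabla_u * J_\lambda) = h(A_k * J_{\lambda - \nu_k}) \simeq h(A_0 * J_{\lambda - \nu_k}) \simeq h(\nabla_u * J_{\lambda + \nu - \nu_k}),\]
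where the last step conjugates by $J_\nu$. Replacing $\nu$ by a large multiple makes $\hgt(\nu - \nu_k)$ as large as we like. Then the right side vanishes by Lemma \ref{Crude}\ref{C2}. This proves ($\star$).

Now let $w = yt_\mu x^{-1} \neq 1$ be as in Proposition \ref{AffineBraid}\ref{A2}.
\begin{enumerate}
\item[-] If $\hgt \mu > 0$, then $h(\nabla_w) \simeq h(\nabla_x^{-1} * \nabla_y * J_\mu)$. This vanishes by ($\star$), since $\nabla_x^{-1} * \nabla_y$ lies in the subcategory generated by the $\nabla_u$ with $u \in \Wf$.
\item[-] If $\hgt \mu = 0$, then $t_\mu$ is central of length zero. So $\nabla_w \simeq \nabla_{yx^{-1}} * J_\mu$, and ($\star$) applies directly. \qedhere
\end{enumerate}
\end{proof}

\subsection*{Generation}
We argue one stratum at a time.

\begin{proposition}\label{Generation}
Axiom \ref{H4} holds.
\end{proposition}
\begin{proof}
By \ref{H1} and \ref{H2}, the subcategory generated by the $\nabla_w$ is closed under convolution and contains their inverses. By Proposition \ref{AffineBraid}\ref{A1}, it contains $J_\lambda * \nabla_x$ for all $\lambda \in \bLambda$ and $x \in \Wf$. We show that these objects generate.

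Let $\St_{\leq x}$ be the preimage of the Schubert variety of $x$, and let $\St_{<x}$ be the complement of $\St_x$ in it. Choose a reduced word $x = s_1 \cdots s_k$. Modulo complexes supported on $\St_{<x}$, we have
\[\nabla_x \equiv \cO_{\sfY_{s_1}} * \cdots * \cO_{\sfY_{s_k}}.\]
The $\sigma$-twisted loop stack of $\pt/\sfH$ is $\sfH\sigma/\sfH$, and twisted loops commute with derived fiber products. So the right side is the direct image of the structure sheaf of the twisted loop stack of
\[\pt/\sfB \times_{\pt/\sfP_{s_1}} \pt/\sfB \times \cdots \times_{\pt/\sfP_{s_k}} \pt/\sfB.\]
This Bott--Samelson stack maps to the Schubert variety of $x$, isomorphically over the open cell $\pt/\sfB_x$. Hence $J_\lambda * \nabla_x$ is supported on $\St_{\leq x}$. Away from $\St_{<x}$ it is the line bundle $\cO(\lambda)$ on $\St_x$.

By Lemma \ref{LineBundles} and d\'evissage, these line bundles generate all coherent complexes on $\St \setminus \St_{<x}$ that are supported on $\St_x$. Restriction to an open substack is the Verdier quotient by the complexes supported on its complement. So by induction on $x$, our subcategory contains every coherent complex supported on $\St_{\leq x}$.
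\end{proof}

On a single stratum we needed the following fact.

\begin{lemma}\label{LineBundles}
The line bundles $\cO(\lambda)$ generate $\Coh(\sfB_x\sigma/\sfB_x)$.
\end{lemma}
\begin{proof}
The stack is smooth, so coherent complexes on it are perfect. Let $i$ be the inclusion of $\sfT\sigma/\sfT$, and let $q$ be the projection onto it. Since $\sfT\sigma$ is affine and $\sfT$ is diagonalizable, the $\cO(\lambda)$ generate $\Perf(\sfT\sigma/\sfT)$. Every object of that category is a finite direct sum of its parts of fixed height.

Let $A$ be a nonzero perfect complex, and let $A_n$ be the nonzero part of $i^*A$ of least height $n$. The ring $\cO(\sfB_x\sigma)$ is nonnegatively graded by height, with degree zero part $\cO(\sfT\sigma)$. By the graded Nakayama lemma, $A_n$ exists, and the module underlying $A$ has heights $\geq n$ with height $n$ part $A_n$. So Lemma \ref{Weights} gives
\[\Hom(q^*A_n, A) \simeq \Hom(A_n, A_n).\]
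The identity corresponds to a map $q^*A_n \rightarrow A$. Passing to its cone removes the summand $A_n$ from $i^*A$. After finitely many such steps we reach zero.
\end{proof}

\section{Proof of the equivalence}
It remains to verify \ref{H5} on the coherent side. We do this by base change to the Bruhat cell of the twisted Coxeter element, which is a stacky form of Steinberg's section \cite{Ste65}.

\subsection*{The Coxeter cell}
Let $\sfB^+$ be the positive Borel subgroup, and put
\[\Sigma \coloneqq (\sfB^+c\sfB^+\sigma)/\sfB^+, \qquad \sfM \coloneqq \sfX \times_{\sfG\sigma/\sfG} \Sigma,\]
where the fiber product is derived. We view $\Sigma$ as a stack over $\pt/\sfT$.

\begin{lemma}\label{Cell}
There is an isomorphism $\sfM \simeq (\Spec \tR)/\sfT$ over $\pt/\sfT$ and over $\Spec R$. The line bundle $\cO(\lambda)$ pulls back to the free module on a generator of degree $\lambda$.
\end{lemma}
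\begin{proof}
Suppose that $g \in \sfB^+c\sfB^+\sigma$ fixes a flag $p \in \sfB^+v\sfB/\sfB$, where $v$ is in the Weyl group of $\sfG$. Then $p = gp$ lies in $\sfB^+c\sfB^+\sigma(v)\sfB/\sfB$. Apply the letters of $c$ one at a time. The letter $s_{\alpha_i}$ either changes the current cell $v'$ to $s_{\alpha_i}v'$, or leaves it alone. The second is possible only if $s_{\alpha_i}v' > v'$.

So $v = c_E\sigma(v)$ for some $E$, which says that $c_E\sigma$ is conjugate to $\sigma$. By \eqref{Fixed}, $E$ is empty. Hence $\sigma(v) = v$ and $s_{\alpha_i}v > v$ for all $i$. This forces $v = 1$.

Thus $p$ always lies in the open orbit $\sfB^+/\sfT$, and
\[\sfM = (\sfB\sigma \cap \sfB^+c\sfB^+\sigma)/\sfT.\]
The intersection is transverse, because $\sfB \rightarrow \sfG/\sfB^+$ is smooth. Since $c$ has no repeated letters, its Deodhar decomposition \cite{Deo85} has a single piece. That is, the intersection consists of the elements
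\[u_{-\alpha_1}(b_1) \cdots u_{-\alpha_l}(b_l)\,\sigma t, \qquad b_i \in \mathbf{G}_m, \quad t \in \sfT,\]
where $u_{-\alpha_i}$ are the root subgroups. The monomial $\mu(t)\prod b_i^{k_i}$ has weight $(1 - \sigma)\mu + \sum k_i\alpha_i$. So Lemma \ref{Lattice} identifies the graded ring of functions with $\tR$. The remaining assertions are clear from this description.
\end{proof}

Base change to $\Sigma$, followed by direct image, gives a monoidal functor
\[\bV: \Coh_\sfG(\St) \rightarrow \QCoh(\sfM \times_\Sigma \sfM) \rightarrow \QCoh(\sfM \times_{\pt/\sfT} \sfM) = \Bim.\]

\begin{proposition}\label{Section}
The functor $\bV$ satisfies \ref{H5}.
\end{proposition}
\begin{proof}
By Lemma \ref{Cell}, $\bV$ is the identity on $R$, and $\bV J_\lambda \simeq \tR_{t_\lambda}$. By Proposition \ref{AffineBraid}\ref{A2}, it remains to show that $\bV\nabla_s \simeq \tR_s$ for simple $s \in \Wf$.

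The left module underlying $\bV A$ is the pullback of $A * \cO$ to $\sfM$. So by Proposition \ref{RankOne}\ref{R2}, both $\bV\Delta_s$ and $\bV\nabla_s$ are free on one generator of degree zero. We apply Lemma \ref{Identify} to $\bV\nabla_s$. Hypothesis (a) follows from Proposition \ref{RankOne}\ref{R1}. Hypothesis (b) holds because the two maps $\sfZ \rightarrow \Spec R$ differ by $s$.

For (c), choose a lift $\dot c$ of $c$. For $\mu \in \Lambda$, consider the function
\[u\dot c\sigma t'u' \mapsto \mu(t') \qquad (u, u' \in \sfU^+, \ t' \in \sfT)\]
on $\sfB^+c\sfB^+\sigma$. It is invariant under conjugation by $\sfU^+$, and it has weight $(1 - c\sigma)\mu$. Since it comes from $\Sigma$, its left and right actions on any $\bV A$ agree.

Its pullback to $\Spec \tR$ is a unit. Right multiplication by $t \in \sfT$ scales it by $\mu(t)$, so it equals $\pm\mu(t)\prod b_i^{k_i}$ for some $k$. Under Lemma \ref{Lattice}, this monomial corresponds to
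\[((1 - c\sigma)\mu, \ \mu - \eta(1 - c\sigma)\mu) = ((1 - c\sigma)\mu, \ \mu_0) \in \tPi.\]
These elements are $\Wf$-invariant, and $(1 - c\sigma)\Lambda$ has finite index in $\Lambda'$. So (c) holds.
\end{proof}

\subsection*{Proof of Theorem \ref{Main}}
By Theorem \ref{ConstructibleSystem}, the category $\cH^{\cpt}$ has a Hecke system. By Lemma \ref{Crude}\ref{C1} and Propositions \ref{AffineBraid}, \ref{Orthogonality}, \ref{Generation} and \ref{Section}, so does $\Coh_\sfG(\St)$. Theorem \ref{Recognition} gives a monoidal equivalence
\[\cH^{\cpt} \simeq \Coh_\sfG(\St).\]
It is the identity on $R$, and by Proposition \ref{AffineBraid}\ref{A1} it sends $\nabla_{t_\lambda}$ to $J_\lambda$ for dominant $\lambda$. Passing to ind-completions proves the theorem. \qed

\end{document}
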